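# Resonances for Fibered Schrödinger Operators with Weak Gaussian Disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a stationary Gaussian field on $\mathbb R^d$. The operator $-\Delta+\lambda V$ decomposes into fibers acting on the probability space, and at $\lambda=0$ each plane wave is an embedded eigenvector of its fiber. Duerinckx and Shirley conjectured that weak disorder turns the corresponding eigenvalue into a resonance. We prove their local resonance conjecture, in every dimension, for a class of analytic covariances that includes $e^{-|x|^2}$. The fibered resolvent continues meromorphically to a disc independent of $\lambda$, with a single pole given by Fermi's golden rule. With a different space of test vectors, the same holds for $e^{-|x|}$ and the other Matérn covariances. The proof rests on a Feynman-Kac formula in which the covariance is allowed to be complex.

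## 1. Introduction

Let $V$ be a centered stationary Gaussian field on $\mathbb R^d$ with covariance $\gamma$, and let $H:=-\Delta+\lambda V$ with $\lambda\ge0$ small. As an operator on $L^2(\mathbb R^d\times\Omega)$, $H$ is a direct integral over $k\in\mathbb R^d$ of the operators $|k|^2+H_{k,\lambda}$ on $L^2(\Omega)$, where
$$H_{k,\lambda}:=(k+P)^2-|k|^2+\lambda V(0)\tag{1.1}$$
and $P$ generates the translations of the field [7, Section 1.2]. In particular, if $u_t=e^{-itH}u_0$ with $u_0$ deterministic, then
$$\mathbf E[\hat u_t(k)]=e^{-it|k|^2}\,\mathbf E\big[e^{-itH_{k,\lambda}}1\big]\,\hat u_0(k).\tag{1.2}$$

The constant $1$ is an eigenvector of $H_{k,0}$, and its eigenvalue $0$ is embedded in continuous spectrum. Physically, disorder should give a plane wave a lifetime of order $\lambda^{-2}$, visible as a pole of the averaged Green's function below the real axis. Duerinckx and Shirley made this precise.

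**Local resonance conjecture** ([7, Conjecture (LRC)]). *For every compact $\mathcal K\subset\mathbb R^d\setminus\{0\}$ there are $\lambda_0,r>0$ such that, for $k\in\mathcal K$ and $0\le\lambda<\lambda_0$, the resolvent $(H_{k,\lambda}-z)^{-1}$, tested against polynomials in the variables $V(x)$, extends meromorphically from $\operatorname{Im}z>0$ to $|z|<r$ with a unique simple pole.*

We prove this statement under an analyticity assumption on $\gamma$. The precise results are in Section 2, the main one being **Theorem 2.4**. Section 3 deduces them from four propositions, which are proved in Sections 4 and 5.

### 1.1 Overview of Results

The classical way to exhibit a resonance is the complex dilation $x\mapsto e^{i\theta}x$ [1]. Two things go wrong when it is applied to (1.1). First, the dilated potential is a complex Gaussian field. Its imaginary part is unbounded in both directions and is not controlled by the kinetic energy. Second, the dilation does not isolate the eigenvalue: $|k|^2$ remains in the continuous spectrum of $(k+e^{-i\theta}P)^2$.

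For the first problem, we start from the idea behind Gaudreau Lamarre's semigroup theory for Gaussian noise [10], which builds on work of Gorin and Shkolnikov [11]. In the Feynman-Kac formula, the noise is only ever tested against the occupation measure $L$ of the path. Averaging therefore replaces it by the exponential of a multiple of the self-intersection functional
$$\langle L,L\rangle_\gamma:=\iint\gamma(x-y)\,L(dx)L(dy).\tag{1.3}$$
In [10], this is used to treat noises that are not functions. We use it to treat kernels that are not covariances of any real field, since (1.3) still makes sense for them. Taking absolute values bounds the resulting path integral by a quantity of order $e^{C\lambda^2t^2}$, which has no Laplace transform. **Proposition 3.1** shows that cancellations reduce the cost of the disorder to $e^{o(1)t}$ as $\lambda\to0$.

For the second problem, we study the self-energy. When the noise is real and only the kinetic term is rotated, a weighted estimate in Fock space continues the self-energy past the unperturbed eigenvalue (**Proposition 3.4**). The two-constants theorem then transfers this gain from real dilations of the noise to imaginary ones.

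### 1.2 Motivation and Earlier Work

#### 1.2.1 Weak-Coupling Limits

The kinetic time scale $t\sim\lambda^{-2}$ was treated by Spohn [23] and Erdős and Yau [9], and, for the averaged wave function, by Chen, Komorowski and Ryzhik [4]. Erdős, Salmhofer and Yau [8] reached times $\lambda^{-2-\kappa}$ for some $\kappa>0$; see also [3] for the lattice. The resolvent estimates of [13, 16] similarly require $\operatorname{Im}z$ to exceed a power of $\lambda$. Schenker [20] pointed out the lack of control on the self-energy up to the real axis. The recent preprint [17] on absolutely continuous spectrum for the lattice Anderson model addresses a different question, and we do not use it.

The closest work is [7]. For smooth compactly supported covariances, it proves a Mourre estimate for a truncation of $H_{k,\lambda}$ and deduces the exponential decay law for $t\le c\lambda^{-2}$. It leaves open both the conjecture and the absolute continuity of $H_{k,\lambda}$ near $0$.

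#### 1.2.2 Related Techniques

Brownian representations of the averaged wave function with a rotated covariance appear in [4, 12]. Dilations of white noise are used in [7], and Hasler and Koberstein [13] use complex dilations on the individual terms of the perturbation series. Shifting Gaussian variables into the complex plane is a device of Constantinescu, Fröhlich and Spencer [6]. Section 5 adapts the Combes-Thomas method [5], guided by the field-theoretic principle that irreducible kernels decay faster than propagators (e.g., [22]). Lemma 3.5 is a simple case of the Bernstein-Siciak theorem on separately analytic functions [21].

## 2. Main Results

We write $\hat f(p)=\int e^{-ip\cdot x}f(x)\,dx$, and $q^2=q\cdot q$ for $q\in\mathbb C^d$. Let $\xi$ be white noise on $\mathbb R^d$, $d\ge1$, extended linearly to complex test functions, and assume that it generates the $\sigma$-algebra of $\Omega$. We use the bilinear pairing $(\phi,\psi):=\mathbf E[\phi\psi]$.

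### 2.1 Noise and Operator

Fix $a>0$ and $s_0\in(0,1/4]$.

**Definition 2.1.** Let $\|f\|_a:=\|e^{a|\cdot|}f\|_2$. The class $\mathcal A$ consists of the real functions $f$ such that
$$s\mapsto f_s:=e^{ds/2}f(e^s\,\cdot),\qquad s\in(-s_0,s_0),$$
extends analytically to the disc $|s|<s_0$, with values in the space normed by $\|\cdot\|_a$. We let $\mathcal P$ be the space of complex polynomials in the variables $\xi(f)$, $f\in\mathcal A$.

Since $\mathcal A$ contains the Hermite functions, $\mathcal P$ is dense in $L^2(\Omega)$.

**Assumption 2.2.** $V(x)=\xi\big(g(\cdot+x)\big)$, where $g\in\mathcal A$ is even and $\int g\neq0$. Moreover, for some $\nu>d$,
$$|\hat g_s(p)|^2\le C(1+|p|)^{-\nu},\qquad p\in\mathbb R^d,\ |s|<s_0.$$

Thus $\gamma=g*g$, $|\gamma(x)|\le Ce^{-a|x|}$, and $\hat\gamma(0)>0$.

**Definition 2.3.** We identify $L^2(\Omega)$ with the Fock space $\bigoplus_{j\ge0}L^2_{\rm sym}((\mathbb R^d)^j)$. On level $j$, we let $P:=-i(\nabla_{y_1}+\dots+\nabla_{y_j})$. We set $\psi(x):=e^{ix\cdot P}\psi$, which amounts to replacing each $\xi(f)$ by $\xi(f(\cdot+x))$. The operator (1.1) is essentially self-adjoint on the vectors of $D(P^2)$ with finitely many nonzero levels (Appendix A), and $H_{k,\lambda}$ denotes its closure.

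### 2.2 Resonances

For $k\ne0$, the golden rule coefficient is
$$\sigma_k:=\lim_{\varepsilon\downarrow0}\int\frac{\hat\gamma(p)}{|k+p|^2-|k|^2-i\varepsilon}\,\frac{dp}{(2\pi)^d},\qquad \operatorname{Im}\sigma_k=\frac{\pi}{2(2\pi)^d|k|}\int_{|k+p|=|k|}\hat\gamma>0.$$

**Theorem 2.4 (Local Resonance).** *Suppose that Assumption 2.2 holds, and let $\mathcal K\subset\mathbb R^d\setminus\{0\}$ be compact. There exist $\lambda_0,r>0$ and, for $k\in\mathcal K$ and $0\le\lambda\le\lambda_0$, a number $z_{k,\lambda}$ and linear functionals $\Psi^\pm_{k,\lambda}$ on $\mathcal P$, with the following properties.*

1. *For all $\phi,\psi\in\mathcal P$ and $\operatorname{Im}z>0$,*
$$\big(\phi,(H_{k,\lambda}-z)^{-1}\psi\big)=\frac{\Psi^+_{k,\lambda}(\phi)\,\Psi^-_{k,\lambda}(\psi)}{z_{k,\lambda}-z}+\mathcal R^{\phi,\psi}_{k,\lambda}(z),$$
*where $\mathcal R^{\phi,\psi}_{k,\lambda}$ extends analytically to $|z|<r$ and is bounded there uniformly in $k$ and $\lambda$.*
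2. *Uniformly in $k\in\mathcal K$ and $|z|<r$,*
$$z_{k,\lambda}=-\lambda^2\sigma_k+O(\lambda^4),\qquad\Psi^\pm_{k,\lambda}(1)=1+O(\lambda^2),\qquad\mathcal R^{1,1}_{k,\lambda}(z)=O(\lambda^2).$$
3. *The quantities $z_{k,\lambda}$, $\Psi^\pm_{k,\lambda}(\phi)$ and $\mathcal R^{\phi,\psi}_{k,\lambda}(z)$ are continuous in $(k,\lambda)$.*

*If all translates of $g$ belong to $\mathcal A$, then $\mathcal P$ contains the polynomials in the $V(x)$, and so the local resonance conjecture holds.*

**Corollary 2.5.** *For $k\in\mathcal K$ and $0<\lambda\le\lambda_0$, the following holds, with constants independent of $k$ and $\lambda$.*

1. *The spectrum of $H_{k,\lambda}$ in $(-r,r)$ is purely absolutely continuous.*
2. *Let $\chi\in C_c^\infty((-r,r);[0,1])$ equal $1$ near $[-r/2,r/2]$. For all $m\in\mathbb N$ and $t\ge0$,*
$$\Big|\mathbf E\big[e^{-itH_{k,\lambda}}\chi(H_{k,\lambda})1\big]-\Psi^+_{k,\lambda}(1)\Psi^-_{k,\lambda}(1)\,e^{-itz_{k,\lambda}}\Big|\le C_m\lambda^2(1+t)^{-m}.$$
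3. $\sup_{t\ge0}\big|\mathbf E[e^{-itH_{k,\lambda}}1]-e^{-itz_{k,\lambda}}\big|\le C\lambda^2$.

**Remark 2.6.** By (1.2), the corollary describes the averaged wave function at fixed $\lambda$ and for all times. Its first item concerns the fibers and does not imply delocalization for $H$; it holds for $d=1$ as well. To the best of our knowledge, neither the conjecture nor that item was known for any short-range Gaussian potential.

### 2.3 Optimality and Examples

**Example 2.7.** The following kernels satisfy Assumption 2.2 with $s_0=1/4$.

1. (**Gaussian type**) Let $g$ be even, with $\int g\neq 0$, and a finite sum of functions $Q(y)e^{-c|y-y_0|^2}$ with $Q$ a real polynomial and $c>0$. For such functions, $f_s$ and $\hat f_s$ have Gaussian decay uniformly in $|s|<1/4$. The family is closed under translations, so the conjecture holds exactly as stated in [7]. These kernels are dense among real even Schwartz functions, and they include the kernel of $\gamma(x)=e^{-|x|^2}$.
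2. (**Matérn**) Let $\hat g(p)=(1+p^2)^{-\mu}$ with $\mu>d/4$. For $|s|<1/4$ and $|\operatorname{Im}p|\le1/4$, we have $\operatorname{Re}(1+e^{-2s}p^2)\ge c(1+|p|^2)$. Hence the assumption holds for small $a$, by the Paley-Wiener theorem. The choice $\mu=(d+1)/4$ gives $\gamma(x)=ce^{-|x|}$.

**Remark 2.8.** Some analyticity is necessary. With $\lambda=0$ and $\phi=\psi=V(0)$, the conjecture forces $R\mapsto\int_{|k+p|=R}\hat\gamma$ to be real analytic near $R=|k|$, which fails for some Schwartz covariances. Assumption 2.2 is stronger than this necessary condition. We do not treat compactly supported covariances, non-Gaussian potentials, or the global resonance conjecture of [7].

## 3. Proof Outline

Constants may depend on $g$, on $\mathcal K$, and on $\phi,\psi$ when these appear. We decrease $\lambda_0\le 1$ finitely many times, always independently of $\phi$ and $\psi$.

### 3.1 Step 1. A Feynman-Kac Functional with Complex Parameters

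For $\phi\in\mathcal P$, let $\phi_s$ be obtained by replacing each $\xi(f)$ by $\xi(f_s)$. For real $s$, the map $\phi\mapsto\phi_s$ is the second quantization of a unitary dilation. By analyticity, $\phi_s$ therefore does not depend on how $\phi$ is written. Let $V_s(x):=\xi(g_s(\cdot+x))$ and $\gamma_s:=g_s*g_s$, so that $\mathbf E[V_s(x)V_s(y)]=\gamma_s(x-y)$.

For $\operatorname{Re}b>0$, let $\mathscr G_b(x):=(4\pi b)^{-d/2}e^{-x^2/4b}$. A path $x_0,\dots,x_n$ has occupation measure $L:=\frac1n\sum_{j=1}^n\delta_{x_j}$. With $x_0=0$, define
$$F_n(b,c,q,s):=\int\prod_{j=1}^n\mathscr G_{b/n}(x_j-x_{j-1})\,e^{iq\cdot x_n}\,\mathbf E\Big[\phi_s(x_0)\,e^{-ic\langle L,V_s\rangle}\,\psi_s(x_n)\Big]dx_1\cdots dx_n.$$
This is analytic in $\operatorname{Re}b>0$, $c\in\mathbb C$, $q\in\mathbb C^d$ and $|s|<s_0$; see (4.1) below. Since $e^{-b(q+P)^2}=\int\mathscr G_b(x)e^{ix\cdot(q+P)}dx$, for real $c$ and $s$ we have
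$$F_n(b,c,q,s)=\Big(\phi_s,\big(e^{-b(q+P)^2/n}e^{-icV_s(0)/n}\big)^n\psi_s\Big).\tag{3.1}$$

For real $s$, the field $(\phi_s(x),V_s(x),\psi_s(x))_x$ has the law of $(\phi(e^sx),V(e^sx),\psi(e^sx))_x$. A change of variables gives
$$F_n(b,c,q,0)=F_n(e^{-2s}b,c,e^sq,s).\tag{3.2}$$
By analyticity, (3.2) holds on the convex set of $|s|<s_0$ with $\operatorname{Re}(e^{-2s}b)>0$.

**Proposition 3.1.** *There are $s_1\in(0,s_0/2]$ and $C_0$, depending only on $g$, such that the following holds. Let $D:=\deg\phi+\deg\psi$. For all $n\ge1$, $\tau>0$, $\beta\in(0,1]$, $\lambda\in[0,1]$, $q\in\mathbb C^d$ and $|s|,|s'|<s_1$, and all $b$ with $|b|=\tau$ and $\operatorname{Re}b\ge\beta\tau$,*
$$\big|F_n(b,e^{s'}\lambda\tau,q,s)\big|\le C(1+\tau)^D\exp\Big(\frac{\tau}{\beta}\big(|\operatorname{Im}q|+\lambda^{1/(4d)}\big)^2+C_0\sqrt\lambda\,\tau\Big).$$

### 3.2 Step 2. The Rotated Resolvent

We now fix
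$$\theta:=\min\Big\{\frac{s_1}{20},\frac a{\max_{\mathcal K}|k|}\Big\},\qquad q:=e^{i\theta}k,\qquad\zeta_0:=e^{i\theta}|k|^2,\qquad\rho:=\operatorname{Im}\zeta_0=|k|^2\sin\theta.$$
Note that $\rho=|\operatorname{Im}q|^2/\sin\theta$, and that $\rho$ is bounded above and away from zero on $\mathcal K$. We take $\lambda_0$ so small that, for $\beta=\sin\theta$, the exponential in Proposition 3.1 is at most $e^{7\rho\tau/4}$.

**Proposition 3.2.** *For $\tau>0$, $\lambda\le\lambda_0$ and $|s|<s_1$, the limit*
$$\mathcal C_{\phi,\psi}(\tau,s):=\lim_{n\to\infty}F_n(ie^{-i\theta}\tau,e^s\lambda\tau,q,s)$$
*exists and is analytic in $s$.*

By Proposition 3.1, the Laplace transform
$$R_{\phi,\psi}(\zeta,s):=i\int_0^\infty e^{i\tau\zeta}\,\mathcal C_{\phi,\psi}(\tau,s)\,d\tau$$
is analytic and uniformly bounded on $\{\operatorname{Im}\zeta>2\rho,\ |s|<s_1\}$. Let $M_{\phi,\psi}(z):=(\phi,(H_{k,\lambda}-z)^{-1}\psi)$. We claim that
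$$M_{\phi,\psi}(z)=e^{i\theta}R_{\phi,\psi}(\zeta,i\theta),\qquad\zeta=\zeta_0+e^{i\theta}z,\tag{3.3}$$
whenever $\operatorname{Im}z>0$ and $\operatorname{Im}\zeta>2\rho$.

To see this, let $G_n(t):=F_n(ie^{-2i\theta}t,\lambda t,q,i\theta)$. For $t>0$, apply (3.1) and (3.2) to $F_n(it+\varepsilon,\lambda t,k,0)$ and let $\varepsilon\downarrow0$. This gives
$$G_n(t)=\Big(\phi,\big(e^{-it(k+P)^2/n}e^{-it\lambda V(0)/n}\big)^n\psi\Big).$$
By the Trotter formula for essentially self-adjoint sums [19, Theorem VIII.31], $G_n(t)$ converges boundedly to $(\phi,e^{-it(|k|^2+H_{k,\lambda})}\psi)$.

Next, $G_n$ is analytic near the sector $\{t\neq0:0\le\arg t\le\theta\}$. In that sector $\operatorname{Re}(ie^{-2i\theta}t)\ge|t|\sin\theta$, so Proposition 3.1 gives $|G_n(t)|\le Ce^{2\rho|t|}$. For $\operatorname{Re}z>0$ and $\operatorname{Im}z$ large, we may thus rotate the integral $i\int_0^\infty e^{it(|k|^2+z)}G_n(t)\,dt$ to the ray $t=e^{i\theta}\tau$. Dominated convergence yields (3.3) for these $z$, and analyticity yields it in general.

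### 3.3 Step 3. The Self-Energy

Let $\mathbb D(R)$ be the open disc with center $\zeta_0+2i\rho$ and radius $R\rho$. On $\mathbb D(1)$ we have $\operatorname{Im}\zeta>2\rho$ and $\rho<|\zeta-\zeta_0|<3\rho$.

**Proposition 3.3.** *On $\mathbb D(1)\times\{|s|<s_1\}$,*
$$R_{1,1}=(\zeta_0-\zeta)^{-1}+\lambda^2R^{(2)}+O(\lambda^4),$$
*where $R^{(2)}$ is bounded, analytic and independent of $\lambda$.*

Thus $|R_{1,1}|$ is bounded below if $\lambda_0$ is small. On the same set we define
$$\Sigma:=\zeta_0-\zeta-\frac1{R_{1,1}},\quad X_\phi:=\frac{R_{\phi,1}}{R_{1,1}},\quad Y_\psi:=\frac{R_{1,\psi}}{R_{1,1}},\quad Z_{\phi,\psi}:=R_{\phi,\psi}-\frac{R_{\phi,1}R_{1,\psi}}{R_{1,1}}.\tag{3.4}$$
We can write $\Sigma=\lambda^2\Sigma^{(2)}+\lambda^4\Sigma^{(4)}$, where $\Sigma^{(2)}=(\zeta_0-\zeta)^2R^{(2)}$ is independent of $\lambda$, and $\Sigma^{(4)}:=0$ if $\lambda=0$. The five functions
$$\Sigma^{(2)},\quad\Sigma^{(4)},\quad X_\phi,\quad Y_\psi,\quad Z_{\phi,\psi}\tag{3.5}$$
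are analytic in $(\zeta,s)$ and bounded uniformly in $k$ and $\lambda$.

**Proposition 3.4.** *For real $s\in(-s_1,s_1)$, the functions (3.5) extend analytically in $\zeta$ to the half-plane $\operatorname{Im}\zeta>\rho/2$, with bounds uniform in $s$, $k$ and $\lambda\le\lambda_0$.*

This half-plane contains $\mathbb D(2.5)$. The next lemma passes from real $s$ to $s=i\theta$.

**Lemma 3.5.** *Let $h$ be analytic on $\mathbb D(1)\times\{|s|<s_1\}$ with $|h|\le B$. Suppose that for every real $s$, $h(\cdot,s)$ extends analytically to $\mathbb D(2.5)$ with the same bound. Then $h(\cdot,i\theta)$ extends analytically to $\mathbb D(2.2)$, where it is bounded by $23B$.*

*Proof.* Let $h_j(s)$ be the Taylor coefficients of $h(\cdot,s)$ at the center of the discs. They are analytic in $s$. Cauchy's estimates give $|h_j|\le B\rho^{-j}$ for $|s|<s_1$, and $|h_j|\le B(2.5\rho)^{-j}$ for real $s$. In the upper half-disc of radius $s_1$, the harmonic measure of the diameter seen from $i\theta$ is
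$$\omega=1-\tfrac4\pi\arctan(\theta/s_1)>0.93.$$
Since $\log|h_j|$ is subharmonic and bounded above, the two-constants theorem [18, Section 4.3] gives
$$|h_j(i\theta)|\le B(2.5^{\omega}\rho)^{-j}\le B(2.3\rho)^{-j}.$$
Summing the Taylor series proves the lemma. ∎

### 3.4 Step 4. Proof of Theorem 2.4

Apply Lemma 3.5 to the functions (3.5). From now on, we evaluate them at $s=i\theta$ and regard them as functions of $z$, through $\zeta=\zeta_0+e^{i\theta}z$. Set $\sigma:=e^{-i\theta}\Sigma$.

The disc $\mathbb D(1)$ corresponds to a disc inside $\{\operatorname{Im}z>0\}$. There, (3.3) and (3.4) give
$$M_{\phi,\psi}(z)=e^{i\theta}Z_{\phi,\psi}(z)+\frac{X_\phi(z)Y_\psi(z)}{-z-\sigma(z)}.\tag{3.6}$$
The right side is meromorphic on the disc corresponding to $\mathbb D(2.2)$. So (3.6) persists on the intersection of that disc with the upper half-plane. That disc contains $\{|z|<4r\}$, where $r:=\min_{\mathcal K}\rho/20$.

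We have $\sigma=O(\lambda^2)$ for $|z|<4r$. By Rouché's theorem, $z+\sigma(z)$ has exactly one zero $z_{k,\lambda}$ in $|z|<2r$. This zero is simple, and $z_{k,\lambda}=O(\lambda^2)$. Write
$$-z-\sigma(z)=(z_{k,\lambda}-z)\big(1+\vartheta(z)\big),\qquad\vartheta(z):=\frac{\sigma(z)-\sigma(z_{k,\lambda})}{z-z_{k,\lambda}}.$$
Cauchy's estimates give $\vartheta=O(\lambda^2)$ for $|z|\le2r$. Define
$$\Psi^+_{k,\lambda}(\phi):=\frac{X_\phi(z_{k,\lambda})}{\sqrt{1+\vartheta(z_{k,\lambda})}},\qquad\Psi^-_{k,\lambda}(\psi):=\frac{Y_\psi(z_{k,\lambda})}{\sqrt{1+\vartheta(z_{k,\lambda})}}.$$
The remainder $\mathcal R^{\phi,\psi}_{k,\lambda}$ is then $e^{i\theta}Z_{\phi,\psi}$ minus the difference quotient at $z_{k,\lambda}$ of the bounded analytic function $X_\phi Y_\psi/(1+\vartheta)$. This proves (1). Since $X_1=Y_1=1$ and $Z_{1,1}=0$, it also proves the last two estimates in (2).

To locate the pole, write $\sigma=\lambda^2\sigma^{(2)}+O(\lambda^4)$ with $\sigma^{(2)}:=e^{-i\theta}\Sigma^{(2)}$. For $\operatorname{Im}z>0$, two applications of the resolvent identity give
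$$M_{1,1}(z)=-z^{-1}+\lambda^2z^{-2}\big(V(0),(H_{k,\lambda}-z)^{-1}V(0)\big).$$
Compare this with $M_{1,1}=(-z-\sigma)^{-1}$ and let $\lambda\to0$, using the strong continuity of the resolvent (Appendix A). We find $\sigma^{(2)}(z)=(V(0),(H_{k,0}-z)^{-1}V(0))$, and so $\sigma^{(2)}(0)=\sigma_k$. Hence
$$z_{k,\lambda}=-\sigma(z_{k,\lambda})=-\lambda^2\sigma_k+O(\lambda^4).$$

Finally, for $\operatorname{Im}z>0$, $M_{\phi,\psi}(z)$ is continuous in $(k,\lambda)$ and $\operatorname{Im}M_{1,1}(z)>0$. Thus $\sigma$, $X_\phi$, $Y_\psi$ and $Z_{\phi,\psi}$ are continuous in $(k,\lambda)$ on the upper half of $\{|z|<4r\}$. They are uniformly bounded, so by Vitali's theorem they are continuous in $(k,\lambda)$, locally uniformly on the whole disc. Together with Hurwitz's theorem, this proves (3). ∎

### 3.5 Step 5. Proof of Corollary 2.5

For small $\lambda_0$ we have $\operatorname{Im}z_{k,\lambda}<0$ and $|z_{k,\lambda}|<r/8$. Hence $M_{\bar\psi,\psi}$ extends analytically across $(-r,r)$ for each $\psi\in\mathcal P$, and the spectral measure of $\psi$ is absolutely continuous there. The density of $\mathcal P$ gives (1).

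For (2) we follow Hunziker [14]. Let $M$ be the continuation of $M_{1,1}$, and set $J(z):=M(z)-\overline{M(\bar z)}$. By Stone's formula, the expectation in (2) equals
$$\frac1{2\pi i}\int e^{-itx}\chi(x)J(x)\,dx.$$
Replace $[-r/2,r/2]$ by the lower semicircle with the same endpoints, on which we set $\chi=1$. The only pole crossed is $z_{k,\lambda}$, and it produces the main term. On $r/4<|z|<r$ we have $M(z)=-1/z+O(\lambda^2)$, so $J$ and its derivatives are $O(\lambda^2)$ on the new contour. There $|e^{-itz}|\le1$, and repeated integration by parts proves (2).

Lastly, $(1,(1-\chi(H_{k,\lambda}))1)\le4r^{-2}\|H_{k,\lambda}1\|^2=4r^{-2}\gamma(0)\lambda^2$. So (3) follows from (2). ∎

## 4. Proof of Propositions 3.1 and 3.3

In Steps 1–4, the parameters $b,q,\tau,\beta$ are as in Proposition 3.1.

### 4.1 Step 1. Reduction to an Operator Bound

Say that a function of $(x_0,\dots,x_n)$ has *mass at most $m$* if it is the Fourier transform of a complex measure of total variation at most $m$. Mass is subadditive and submultiplicative. For $f,f'\in L^2$, Plancherel's theorem shows that $\int f(y+x_i)f'(y+x_j)\,dy$ has mass at most $\|f\|_2\|f'\|_2$.

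For complex $f\in L^2$, we have $\mathbf E[e^{i\xi(f)}]=\exp(-\frac12\int f^2)$. Apply this with $f$ equal to $-c\int g_s(\cdot+x)L(dx)$ plus a linear combination of the test functions occurring in $\phi_s(x_0)$ and $\psi_s(x_n)$. Differentiating in the coefficients at zero gives
$$\mathbf E\Big[\phi_s(x_0)e^{-ic\langle L,V_s\rangle}\psi_s(x_n)\Big]=\Pi(x_0,\dots,x_n)\,e^{-\frac12c^2\langle L,L\rangle_{\gamma_s}}.\tag{4.1}$$
Here $\Pi$ has mass at most $C(1+|c|)^D$, uniformly in $n$ and locally uniformly in $s$.

For a bounded weight $\mathcal W(x_0,\dots,x_n)$, define an operator on $L^2(\mathbb R^d)$ by
$$T[\mathcal W]f(x_0):=\int\prod_{j=1}^n\mathscr G_{b/n}(x_j-x_{j-1})\,e^{iq\cdot(x_n-x_0)}\,\mathcal W\,f(x_n)\,dx_1\cdots dx_n.$$
The weight (4.1) is translation invariant. Its operator is thus convolution with an integrable function whose integral is $F_n$, and so $|F_n|$ is at most its norm.

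Let $S$ be the Fourier multiplier $e^{-b(q+p)^2/n}$. Completing the square gives, for real $p$,
$$\operatorname{Re}\big[b(q+p)^2\big]\ge-|b|^2|\operatorname{Im}q|^2/\operatorname{Re}b,\qquad\text{so}\qquad\|S\|\le e^{\tau|\operatorname{Im}q|^2/(\beta n)}.\tag{4.2}$$
If $\chi=\prod_je^{ip_j\cdot x_j}$ is a plane wave, then $T[\chi]$ is a product of $n$ copies of $S$ and of unitary multiplication operators. Therefore
$$\|T[\mathcal W]\|\le m\,e^{\tau|\operatorname{Im}q|^2/\beta}\quad\text{if }\mathcal W\text{ has mass at most }m.\tag{4.3}$$

This proves Proposition 3.1 for $\lambda=0$. For $\lambda>0$, let $K:=e^{2s'}\gamma_s$ and $\kappa:=\lambda^{1/(4d)}$. By (4.1), it is enough to prove that for every plane wave $\chi$,
$$\Big\|T\big[\chi\,e^{-\frac12\lambda^2\tau^2\langle L,L\rangle_K}\big]\Big\|\le e^{\mu\tau+C_0\sqrt\lambda\,\tau},\qquad\mu:=(|\operatorname{Im}q|+\kappa)^2/\beta.\tag{4.4}$$
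The kernel $K$ is even. Assumption 2.2 and Cauchy's estimates give
$$|\hat K(p)-\hat\gamma(p)|\le\delta(1+|p|^2)^{-\nu/2},\qquad\delta:=Cs_1.\tag{4.5}$$

### 4.2 Step 2. Two Auxiliary Fields

For $m\in\mathbb Z^d$, let $Q_m:=m+[0,1)^d$.

**Lemma 4.1.** *There is a continuous function $u$ with $c_1e^{-a'|x|}\le u(x)\le c_2e^{-a'|x|}$, for some $a',c_1,c_2>0$, such that the kernel*
$$\gamma(x-y)-\sum_{m\in\mathbb Z^d}u_m(x)u_m(y),\qquad u_m:=u(\cdot-m),$$
*is positive semidefinite.*

*Proof.* Let $f(x):=e^{-a'|x|}$. For small $a'$,
$$\Big|\gamma*f(x)-f(x)\int\gamma\Big|\le f(x)\int|\gamma(y)|\big(e^{a'|y|}-1\big)dy\le\tfrac12f(x)\int\gamma.$$
Set $u:=c\,\gamma*f$ with $c>0$. For a finitely supported real measure $L$, the Cauchy-Schwarz inequality and Plancherel's theorem give
$$\sum_m\langle L,u_m\rangle^2\le c^2\|f\|_1\sum_m\int f(x-m)(\gamma*L)(x)^2dx\le Cc^2\|\hat\gamma\|_\infty\langle L,L\rangle_\gamma.$$
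It remains to take $c$ small. ∎

Using positive and negative parts, write $\hat K-\hat\gamma=\sum_{j=0}^3i^jD_j$, where each $D_j$ is even and $0\le D_j\le|\hat K-\hat\gamma|$. Let $W_0,\dots,W_3$ be independent real centered stationary Gaussian fields whose covariances have Fourier transforms $D_0,\dots,D_3$. Then $W:=\sum_je^{i\pi j/4}W_j$ satisfies
$$\mathbf E[W(x)W(y)]=(K-\gamma)(x-y).$$
By (4.5), $\mathbf E[W_j(x)^2]\le C\delta$ and $\mathbf E[(W_j(x)-W_j(y))^2]\le C\delta|x-y|^\varepsilon$ for some $\varepsilon>0$. By Kolmogorov's criterion we may take $W_j$ continuous, and $\mathbf E[\sup_{Q_m}W_j^2]\le C\delta$. Let $\bar W_m:=\sup_{Q_m}|W|$.

**Lemma 4.2.** *Let $A>0$. If $\delta$ is small enough, then for every finite $I\subset\mathbb Z^d$,*
$$\mathbf E\Big[\exp\Big(A\sum_{m\in I}\bar W_m^2\Big)\Big]\le2^{|I|}.$$

*Proof.* Assume that $I$ is nonempty. The variable $\mathcal Y_j:=(\sum_{m\in I}\sup_{Q_m}W_j^2)^{1/2}$ is the supremum of the centered Gaussian variables $\sum_{m\in I}t_mW_j(x_m)$ over $\sum t_m^2\le1$ and $x_m\in Q_m$. By (4.5), their variances are at most
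$$\delta\sum_{m,m'}t_mt_{m'}\mathcal J(x_m-x_{m'}),\qquad\hat{\mathcal J}(p)=(1+|p|^2)^{-\nu/2}.$$
The Bessel kernel $\mathcal J$ is bounded, since $\nu>d$, and decays exponentially. So the variances are at most $C\delta$, independently of $I$.

The Borell-TIS inequality [2, Theorem 2.1.1] now gives $\mathbf P[\mathcal Y_j>\mathbf E\mathcal Y_j+y]\le e^{-y^2/(2C\delta)}$ for $y>0$. Also, $(\mathbf E\mathcal Y_j)^2\le C\delta|I|$. Hence, for small $\delta$,
$$\mathbf E\big[e^{4A\mathcal Y_j^2}\big]\le e^{8A(\mathbf E\mathcal Y_j)^2}\,\mathbf E\big[e^{8A(\mathcal Y_j-\mathbf E\mathcal Y_j)_+^2}\big]\le e^{CA\delta|I|}(1+CA\delta)\le2^{|I|/4}.$$
The lemma follows, because $\sum_{m\in I}\bar W_m^2\le4\sum_j\mathcal Y_j^2$ and the $\mathcal Y_j$ are independent. ∎

We set $c_3:=\inf_{Q_0}u$, and we fix $s_1$ so that Lemma 4.2 applies with $A=c_3^{-2}$.

### 4.3 Step 3. An Imaginary Shift

Let $V'$ be a measurable real centered Gaussian field with the covariance in Lemma 4.1, and let $(\omega_m)$ be standard Gaussian variables. We take these independent of each other and of $W$. Define
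$$h_m:=\frac{\bar W_m}{c_3},\qquad U:=V'+W+\sum_m(\omega_m-ih_m)u_m,\qquad\eta_m:=\int_0^{h_m}e^{iy\omega_m+y^2/2}\,dy.$$
Almost surely, the series converges locally uniformly. The shifts $h_m$ are chosen so that
$$\operatorname{Im}U\le0\quad\text{everywhere}.\tag{4.6}$$
Moreover, $|\eta_m|\le h_me^{h_m^2/2}\le e^{h_m^2}$, and Lemma 4.2 gives
$$\mathbf E\prod_{m\in I}|\eta_m|\le\mathbf E\prod_{m\in I}e^{h_m^2}\le2^{|I|}.\tag{4.7}$$

Let $\ell_m:=\lambda\tau\langle L,u_m\rangle\ge0$, so that $\sum_m\ell_m\le C\lambda\tau$. We claim that
$$e^{-\frac12\lambda^2\tau^2\langle L,L\rangle_K}=\mathbf E\Big[e^{-i\lambda\tau\langle L,U\rangle}\prod_m(1+\ell_m\eta_m)\Big].\tag{4.8}$$
By (4.6), the integrand is dominated by $\prod_m(1+\ell_me^{h_m^2})$. By (4.7), this product has expectation at most $e^{C\lambda\tau}$, uniformly in the path. This justifies the exchanges of limits and integrals here and in Step 4.

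For a standard Gaussian $\omega$, we have $\mathbf E[e^{-i\omega\ell}e^{iy\omega+y^2/2}]=e^{-\ell^2/2+y\ell}$. Conditionally on $V'$ and $W$, it follows that
$$\mathbf E_{\omega_m}\big[e^{-i\omega_m\ell_m-h_m\ell_m}(1+\ell_m\eta_m)\big]=e^{-\ell_m^2/2-h_m\ell_m}\Big(1+\ell_m\int_0^{h_m}e^{y\ell_m}dy\Big)=e^{-\ell_m^2/2}.$$
The right side of (4.8) therefore equals $e^{-\frac12\sum_m\ell_m^2}\,\mathbf E[e^{-i\lambda\tau\langle L,V'+W\rangle}]$. This is the left side, by the choice of $V'$ and $W$.

### 4.4 Step 4. Proof of (4.4)

Expand the product in (4.8):
$$\prod_m(1+\ell_m\eta_m)=\sum_{l\ge0}\frac1{l!}\Big(\frac{\lambda\tau}n\Big)^l\sum_{j_1,\dots,j_l=1}^n\ \sum_{m_1,\dots,m_l\text{ distinct}}\ \prod_{i=1}^l\eta_{m_i}u_{m_i}(x_{j_i}).\tag{4.9}$$
By (4.2) and (4.6), the term $l=0$ contributes an operator of norm at most $e^{\mu\tau}$.

Fix $l\ge1$ and $j_1,\dots,j_l$. By symmetry, we may assume that $j_1\le\dots\le j_l$. Set $j_0:=0$ and $j_{l+1}:=n$. Then
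$$T\Big[\chi\,e^{-i\lambda\tau\langle L,U\rangle}\prod_iu_{m_i}(x_{j_i})\Big]=T_0\,u_{m_1}T_1\cdots u_{m_l}T_l.$$
Here $T_i$ is a product of $j_{i+1}-j_i$ copies of $S$ and of multiplication operators, which have norm at most $1$ by (4.6).

Let $\mathbf e$ be a unit vector. Conjugation by $e^{\kappa\mathbf e\cdot x}$ fixes multiplication operators and replaces $q$ by $q+i\kappa\mathbf e$ in $S$. Using (4.2) and choosing $\mathbf e$ parallel to $y-y'$, we obtain
$$\|\mathbf 1_{Q_y}T_i\mathbf 1_{Q_{y'}}\|\le Ce^{-\kappa|y-y'|}e^{\mu\tau(j_{i+1}-j_i)/n},\qquad y,y'\in\mathbb Z^d.$$
For $f,f'\in L^2(\mathbb R^d)$, this gives the deterministic bound
$$|\langle f,T_0u_{m_1}\cdots u_{m_l}T_lf'\rangle|\le e^{\mu\tau}\!\!\sum_{y_0,\dots,y_{l+1}\in\mathbb Z^d}\!\!\|f\|_{L^2(Q_{y_0})}\|f'\|_{L^2(Q_{y_{l+1}})}\prod_{i=0}^lCe^{-\kappa|y_i-y_{i+1}|}\prod_{i=1}^l\sup_{Q_{y_i}}u_{m_i}.$$

Multiply by $\prod_i|\eta_{m_i}|$ and take the expectation. As the $m_i$ are distinct, this costs at most $2^l$ by (4.7). Next, sum over the $m_i$ using $\sum_m\sup_{Q_y}u_m\le C$. Finally, sum over the $y_i$ using Young's inequality and $\sum_ye^{-\kappa|y|}\le C\kappa^{-d}$. The result is at most
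$$e^{\mu\tau}C^l(C\kappa^{-d})^{l+1}\|f\|_2\|f'\|_2\le e^{\mu\tau}(C_0\kappa^{-2d})^l\|f\|_2\|f'\|_2.$$
There are $n^l$ choices of $j_1,\dots,j_l$ in (4.9). Summing over $l$ bounds the norm in (4.4) by $\exp(\mu\tau+C_0\lambda\kappa^{-2d}\tau)$. Since $\lambda\kappa^{-2d}=\sqrt\lambda$, this proves (4.4) and Proposition 3.1. ∎

### 4.5 Step 5. Proof of Proposition 3.3

This step uses Proposition 3.2, which is proved independently of it in Section 5.1.

Take $\phi=\psi=1$ and the parameters of Proposition 3.2. The function $\langle L,L\rangle_{\gamma_s}$ has mass at most $\|g_s\|_2^2$. Expanding the exponential in (4.1) and applying (4.3), we get
$$F_n=\sum_{m\ge0}\lambda^{2m}F_{n,m},\qquad F_{n,0}=e^{-i\tau\zeta_0},\qquad|F_{n,m}|\le e^{\rho\tau}\frac{(C\tau^2)^m}{m!}.$$
By Vitali's theorem in $\lambda$, the coefficient $F_{n,1}$ converges to some $\mathcal C^{(2)}(\tau,s)$, which is analytic in $s$. We have
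$$\big|\mathcal C_{1,1}-e^{-i\tau\zeta_0}-\lambda^2\mathcal C^{(2)}\big|\le C(\lambda\tau)^4e^{7\rho\tau/4}.$$
For $\lambda\tau\le1$, this follows from the series. For $\lambda\tau>1$, it follows by bounding the three terms separately, the first by Proposition 3.1. Taking Laplace transforms proves the proposition. ∎

## 5. Proof of Propositions 3.2 and 3.4

Fix a real $s\in(-s_1,s_1)$, and write $\lambda':=e^s\lambda$. In Fock space, $V_s(0)=\mathbf a^*+\mathbf a$, where
$$(\mathbf a^*u)(y)=j^{-1/2}\sum_{i=1}^jg_s(y_i)\,u(y^i),\qquad y=(y_1,\dots,y_j),$$
and $y^i$ denotes $y$ with $y_i$ removed. Let $\Phi$ be the compression of $V_s(0)$ to the levels $0,\dots,N$. It is bounded and self-adjoint. On these levels, define
$$A^N:=e^{-i\theta}(q+P)^2+\lambda'\Phi.$$
By (4.2), the numerical range of $A^N$ lies in $\{\operatorname{Im}\zeta\le\rho\}$, and $\|e^{-i\tau A^N}\|\le e^{\rho\tau}$ for $\tau\geq0$. We always take $N>D$.

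### 5.1 Step 1. Proof of Proposition 3.2

Let $F_n$ be as in Proposition 3.2, and let $F_n^N$ be given by (3.1) with $\Phi$ in place of $V_s(0)$. By the Trotter formula for bounded perturbations, $F_n^N\to(\phi_s,e^{-i\tau A^N}\psi_s)$ as $n\to\infty$.

The operator $V_s(0)$ maps the levels $\le j$ into the levels $\le j+1$, with norm at most $2\sqrt{j+1}\,\|g\|_2$, and $P$ preserves levels. So in the expansions of $F_n$ and $F_n^N$ in powers of $\lambda'$, the $m$-th coefficients are bounded by
$$Ce^{\rho\tau}(C\tau)^m\sqrt{(m+D)!}\,/\,m!,$$
and they coincide when $m+D\le N$. Hence $F_n^N\to F_n$ as $N\to\infty$, uniformly in $n$. It follows that
$$\lim_{n\to\infty}F_n=\lim_{N\to\infty}\big(\phi_s,e^{-i\tau A^N}\psi_s\big),$$
with both limits existing. Proposition 3.1 and Vitali's theorem extend the convergence of $F_n$ to all complex $|s|<s_1$. ∎

### 5.2 Step 2. Schur Complement

By Step 1 and dominated convergence,
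$$R^N_{\phi,\psi}(\zeta):=\big(\phi_s,(A^N-\zeta)^{-1}\psi_s\big)\longrightarrow R_{\phi,\psi}(\zeta,s),\qquad\zeta\in\mathbb D(1).$$
Let $\bar A$ be the compression of $A^N$ to the levels $1,\dots,N$. For $\operatorname{Im}\zeta>\rho$, set $\bar R:=(\bar A-\zeta)^{-1}$. Let $\phi^\perp:=\phi_s-\mathbf E\phi$, and similarly for $\psi$.

We have $A^N1=\zeta_01+\lambda'g_s$. By the Schur complement formula, the quantities (3.4) formed from $R^N$ are
$$\begin{aligned}\Sigma^N&=\lambda'^2(g_s,\bar Rg_s),&X^N_\phi&=\mathbf E\phi-\lambda'(\phi^\perp,\bar Rg_s),\\ Z^N_{\phi,\psi}&=(\phi^\perp,\bar R\psi^\perp),&Y^N_\psi&=\mathbf E\psi-\lambda'(g_s,\bar R\psi^\perp).\end{aligned}\tag{5.1}$$
On $\mathbb D(1)$, they converge to the functions (3.4) as $N\to\infty$. We now continue them to $\operatorname{Im}\zeta>\rho/2$, with bounds independent of $N$.

### 5.3 Step 3. A Weight on Fock Space

Let $v:=\frac12\operatorname{Im}q\neq0$. The choice of $\theta$ gives $2|v|\le a$. Define
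$$\Theta(y):=\max\{0,v\cdot y_1,\dots,v\cdot y_j\}+\min\{0,v\cdot y_1,\dots,v\cdot y_j\}.$$
This function is symmetric and Lipschitz, and $|\Theta(y)|\le|v|\sum_i|y_i|$. It has two further properties.

**(a)** On each level $j\ge1$, we have $\sum_i\nabla_{y_i}\Theta=\mathfrak m(y)\,v$ almost everywhere, with $\mathfrak m(y)\in\{1,2\}$. Indeed, $\mathfrak m$ counts how many of the two terms of $\Theta$ are nonzero.

**(b)** We have $|\Theta(y)-\Theta(y^i)|\le|v||y_i|$, and for each $y$ this difference is nonzero for at most two indices $i$. Indeed, it vanishes unless $v\cdot y_i$ is the strict maximum or the strict minimum of $0,v\cdot y_1,\dots,v\cdot y_j$.

For complex $|w|<2$, let $\mathbf a^*_w$ be defined like $\mathbf a^*$, with $g_s(y_i)$ replaced by $g_s(y_i)e^{-w(\Theta(y)-\Theta(y^i))}$. By (b) and the Cauchy-Schwarz inequality,
$$|(\mathbf a_w^*-\mathbf a^*)u(y)|^2\le\frac2j\sum_{i=1}^je^{2a|y_i|}g_s(y_i)^2|u(y^i)|^2.$$
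Integrating gives $\|\mathbf a_w^*-\mathbf a^*\|\le\sqrt2\,\|g_s\|_a$. The point is that this bound does not grow with the level, whereas the norm of $\mathbf a^*$ does.

Let $\Phi_w$ be the compression of $\mathbf a_w^*+(\mathbf a^*_{-\bar w})^*$ to the levels $1,\dots,N$. It is analytic in $w$, $\Phi_0$ is self-adjoint, and
$$\|\Phi_w-\Phi_0\|\le2\sqrt2\,\|g_s\|_a\le C.\tag{5.2}$$
Write $\langle\cdot,\cdot\rangle$ for the inner product, antilinear in its first argument. On $D(P)$, restricted to these levels, consider the form
$$\mathfrak t_w(u',u):=e^{-i\theta}\big\langle(\bar q+P+i\bar w\mathfrak mv)u',(q+P-iw\mathfrak mv)u\big\rangle+\lambda'\langle u',\Phi_wu\rangle.$$
It differs from $e^{-i\theta}\langle Pu',Pu\rangle$ by an infinitesimally form-bounded term, so it is closed and sectorial. The associated m-sectorial operators $A_w$ form an analytic family of type (B) [15, Theorem VII.4.2], with $A_0=\bar A$. For imaginary $w$, the operator $e^{w\Theta}$ is unitary and preserves $D(P)$, and (a) gives $A_w=e^{-w\Theta}\bar Ae^{w\Theta}$.

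Set $u_1:=(\operatorname{Re}q+P+(\operatorname{Im}w)\mathfrak mv)u$ and $u_2:=(2-(\operatorname{Re}w)\mathfrak m)vu$. The first term of $\mathfrak t_w(u,u)$ is $e^{-i\theta}\langle u_1-iu_2,u_1+iu_2\rangle$. Its imaginary part is
$$-\sin\theta\,\|u_1\|^2+\sin\theta\,\|u_2\|^2+2\cos\theta\,\operatorname{Re}\langle u_1,u_2\rangle\le\frac{\|u_2\|^2}{\sin\theta}.$$
Together with (5.2), this gives $\operatorname{Im}\mathfrak t_w(u,u)\le C\|u\|^2$ for all $|w|<2$. For $w=1$, property (a) gives $\|u_2\|\le|v|\|u\|$. Since $|v|^2/\sin\theta=\rho/4$, for small $\lambda_0$ we get
$$\operatorname{Im}\mathfrak t_1(u,u)\le\Big(\frac\rho4+C\lambda\Big)\|u\|^2\le\frac{3\rho}8\|u\|^2.$$
Outside the closure of its numerical range, an m-sectorial operator has a resolvent bounded by the inverse distance to that set. Hence
$$\|(A_1-\zeta)^{-1}\|\le8/\rho,\qquad\operatorname{Im}\zeta>\rho/2.\tag{5.3}$$

### 5.4 Step 4. Proof of Proposition 3.4

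Let $u,u'\in\{g_s,\phi^\perp,\psi^\perp\}$. By Wick's formula, these are finite linear combinations of symmetrized tensor products of functions $f_s$ with $f\in\mathcal A$, and the coefficients do not depend on $s$. Thus $e^{-w\Theta}u$ and $e^{w\Theta}u'$ are analytic in $|w|<2$, with norms bounded uniformly in $s$ and $k$.

For $\operatorname{Im}\zeta$ large, the function
$$w\mapsto\big(e^{w\Theta}u',(A_w-\zeta)^{-1}e^{-w\Theta}u\big)$$
is analytic on $|w|<2$ and constant on the imaginary axis. It is therefore constant, and
$$(u',\bar Ru)=\big(e^{\Theta}u',(A_1-\zeta)^{-1}e^{-\Theta}u\big).$$
This identity extends to $\operatorname{Im}\zeta>\rho$ by analyticity. By (5.3), its right side is analytic and uniformly bounded for $\operatorname{Im}\zeta>\rho/2$. This continues all the functions (5.1).

It remains to expand $\Sigma^N$. Let $R_0$ be the resolvent in (5.3) for $\lambda=0$; it preserves levels. We have
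$$(A_1-\zeta)^{-1}=R_0-\lambda'R_0\Phi_1R_0+\lambda'^2R_0\Phi_1(A_1-\zeta)^{-1}\Phi_1R_0.$$
The middle term vanishes between vectors of level one. On that level, $\Phi_1$ and $\Phi_1^*$ are bounded uniformly in $N$. Consequently, for $\operatorname{Im}\zeta>\rho/2$ and uniformly in $N$,
$$\Sigma^N=\lambda^2e^{2s}\big(e^\Theta g_s,R_0e^{-\Theta}g_s\big)+O(\lambda^4).$$

By Montel's theorem, the continued functions (5.1) converge on this half-plane along a subsequence $N\to\infty$. The limits extend $\Sigma$, $X_\phi$, $Y_\psi$ and $Z_{\phi,\psi}$, with the same bounds. The coefficient of $\lambda^2$ above depends on neither $N$ nor $\lambda$, so letting $\lambda\to0$ shows that it equals $\Sigma^{(2)}$ on $\mathbb D(1)$. This gives the bounded extensions of $\Sigma^{(2)}$ and $\Sigma^{(4)}$. ∎

## Appendix A. Self-Adjointness

Essential self-adjointness of the fibers is proved in [7]. We include a short argument for the core used here.

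Let $u=(u_j)$ be in the kernel of $H_{k,\lambda}^*\mp i$, where the adjoint is taken on the domain in Definition 2.3. Testing against vectors of level $j$ shows that $u_j\in D(P^2)$ and, with $\mathbf a$ as in Section 5 for $s=0$,
$$(H_{k,0}\mp i)u_j+\lambda(\mathbf a^*u_{j-1}+\mathbf au_{j+1})=0.$$
Take the inner product with $u_j$, sum over $j\le N$, and take imaginary parts. This gives
$$\sum_{j\le N}\|u_j\|^2\le\lambda\|g\|_2\sqrt{N+1}\,\|u_N\|\|u_{N+1}\|.$$
After division by $\sqrt{N+1}$, the right side is summable in $N$, which forces $u=0$.

All the $H_{k,\lambda}$ thus share a core, on which they depend strongly continuously on $(k,\lambda)$. Their resolvents are therefore strongly continuous in $(k,\lambda)$ [19, Theorem VIII.25].
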